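\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbQ}{\mathbf{Q}}
\newcommand{\bbZ}{\mathbf{Z}}
\newcommand{\bbC}{\mathbf{C}}
\newcommand{\bbN}{\mathbf{N}}
\newcommand{\bbG}{\mathbf{G}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\fP}{\mathsf{P}}
\newcommand{\DA}{\mathbf{DA}_{\mathrm{ct}}}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\dR}{\mathrm{dR}}
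\newcommand{\B}{\mathrm{B}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\geo}{\mathrm{geo}}
\newcommand{\mot}{\mathrm{mot}}
\newcommand{\dif}{\mathrm{diff}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Diff}{\mathbf{Diff}}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title{The period conjecture for Euler--Mellin integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a subfield of $\bbC$. An Euler--Mellin integral $\int_\gamma f_1^{s_1}\cdots f_r^{s_r}\omega$ over $k$ is a function of the exponents $s_j$ and of the algebraic parameters of the integrand. We attach to these integrals a space of formal periods, built from perverse Nori motives on a torus, and we prove the functional period conjecture for it: every linear or algebraic relation among them follows from bilinearity, from functoriality with respect to motives, and from the evaluation of constant periods. No genericity or non-resonance condition is imposed.

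We also characterize the period functions as the solutions of exponential type of the differential-difference systems of geometric origin. In the absence of parameters, we identify the difference Galois group with the geometric part of a motivic Galois group and express the transcendence degree of the periods in motivic terms. This extends to variable exponents the functional period theorems of Ayoub, Nori and Bakker--Tsimerman.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Let $k$ be a subfield of $\bbC$. All $k$-varieties in this paper are quasi-projective. We fix an integer $r\geqslant 0$ and write $T$ for the torus $\bbG_{m,k}^r$.

We determine all the relations satisfied by the Euler--Mellin integrals
\begin{equation}\label{eq:EM}
I(y,s)=\int_{\gamma_y}f_1^{s_1}\cdots f_r^{s_r}\,\omega
\end{equation}
as functions of $y$ and of $s=(s_1,\dots,s_r)$. Here $y$ runs through the base of a family of $k$-varieties, the $f_j$ are invertible functions on the total space, $\omega$ is a relative algebraic form, and $\gamma_y$ is a compact relative cycle carrying a determination of the $\log f_j$. The Beta function and the classical hypergeometric functions are of this type up to elementary and Gamma factors, as one sees by using Pochhammer contours.

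The answer is the one predicted by the philosophy of Grothendieck and Kontsevich--Zagier. Once one is allowed to replace a constant period by its value, every relation comes from morphisms of motives. Like all functional period theorems, ours is relative to the constants, and it gives no information on the relations among numerical periods.

\subsubsection*{The expected picture and previous results}

The conjecture of Kontsevich--Zagier \cite{KZ} asserts that all relations among numerical periods follow from linearity, change of variables and Stokes' formula. After inverting $2\pi i$, these rules amount to bilinearity and to functoriality with respect to Nori motives (see the book \cite{HMS} by Huber--M\"uller-Stach). This conjecture is wide open. Its analogue for periods depending on algebraic parameters, which is the case $r=0$ of \eqref{eq:EM}, is a theorem. It is due, in different forms, to Ayoub \cite{Ayoub15}, to Nori (unpublished) and to Bakker--Tsimerman \cite{BT}.

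The exponents are not algebraic parameters. The integrals satisfy difference equations with respect to them, and a non-rational value of $s$ does not define a motive. The structure of these difference equations was worked out by Loeser--Sabbah in \cite{LS1,LS2} by means of the algebraic Mellin transform. The sheaf-theoretic counterpart is the Tannakian category of perverse sheaves on a torus of Gabber--Loeser \cite{GL} (see also Katz's book \cite{Katz}). In one variable, Mellin transforms of solutions of Picard--Fuchs equations are the motivic Gamma functions of Bloch--Vlasenko's \cite{BV}.

In \cite{BD}, Brown--Dupont raise the question of a theory of motives for hypergeometric integrals viewed as functions of their exponents. They construct Tannakian lifts of the Lauricella functions in a category of realizations. Any such theory comes with a period conjecture, which states that the motivic relations among these functions are the only ones. We formulate this conjecture using perverse motives, and we prove it relative to the constants. We know of no earlier result in this generality for $r\geqslant1$.

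\subsubsection*{Outline of the paper}

Let $S$ be a smooth affine $k$-variety, let $x\in S(\bbC)$ and put $X=S\times T$. We use the category $\sM(X)$ of perverse Nori motives of Ivorra--Morel \cite{IM}, with the tensor structure of Terenzi \cite{Terenzi}. An object $M$ of this category has a module of de Rham classes $\omega$ and a space of twisted cycles $\gamma$. The two are paired with values in the ring $\sE$ of holomorphic functions of $(y,s)$, defined for $y$ near $x$, which are of exponential type in $s$. The symbols $[M,\omega,\gamma]$, subject to bilinearity and functoriality, span a space of formal periods $\fP(X)$. It is a module over the complexified ring $\fP(k)$ of formal numerical periods. Our main result, Theorem~\ref{theo:main}, says that the period map
\[
\fP(X)\otimes_{\fP(k)}\bbC\longrightarrow\sE
\]
is injective, and it describes the image. No polynomial in the $s_j$ or in the $e^{2\pi i s_j}$ is inverted.

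The proof has a motivic part and an analytic part. In Section~\ref{sec:prelim} we show that, after evaluation of the constants, matrix coefficients of motives become functorial for all morphisms of perverse sheaves of geometric origin. This is a form of the theorem of the fixed part. It is close to Jacobsen's \cite{Jacobsen} and to the comparison theorem of Jacobsen--Terenzi \cite{JT}, and the use of universal extensions in such questions is as in D'Addezio--Esnault's \cite{DE}. In Section~\ref{sec:periods} we use the classical Fourier--Borel transform to show that twisted cycles are exactly the solutions in $\sE$ of the de Rham module. The two parts are combined in Section~\ref{sec:main}. The last step, which consists in passing to the subobject generated by $\omega$, is the usual one for linear relations among periods (see Huber's \cite{Huber}).

Section~\ref{sec:Galois} deals with the case $S=\Spec k$. Convolution turns a quotient of $\sM(T)$ into a Tannakian category. We prove that its group is an extension of the motivic Galois group of $k$ by the difference Galois group (Theorem~\ref{theo:exact}). We then obtain the form of the period conjecture that concerns transcendence degrees (Theorem~\ref{theo:trdeg}).

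\section{Preliminaries on perverse motives}\label{sec:prelim}

In this section $X$ is an arbitrary $k$-variety, with structural morphism $a:X\ra\Spec k$. We denote by $\sP(X)$ the category of algebraically constructible perverse sheaves of complex vector spaces on $X^\an$.

\subsection{Reminder}

Let $\DA(X)$ be the triangulated category of constructible \'etale motives with rational coefficients. The category $\sM(X)$ is the universal abelian category through which the perverse cohomology of the Betti realization of $\DA(X)$ factors. We write $M_\bbC\in\sP(X)$ for the complexified Betti realization of $M\in\sM(X)$. We need the following three facts.

\smallskip
\textbf{(M1)} The category $\sM(X)$ is abelian and $\bbQ$-linear, and $M\mapsto M_\bbC$ is faithful and exact. There is a homological functor $H^0_\sM:\DA(X)\ra\sM(X)$ lifting the perverse cohomology of the Betti realization, and every object of $\sM(X)$ is a quotient of some $H^0_\sM(A)$. The category $\sM(k)$ is Nori's Tannakian category of motives. (See \cite[\S\S1--2]{IM}.)

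\smallskip
\textbf{(M2)} The categories $\Db(\sM(X))$ carry the six operations, and the Betti realization commutes with them. (See \cite[Theorem~5.1]{IM} for direct and inverse images, and the main theorem of \cite{Terenzi} for the tensor product and the internal $\Hom$.)

\smallskip
\textbf{(M3)} The category $\DA(X)$ is generated, as a thick subcategory, by the objects $f_*\bbQ_Y(n)$ with $f:Y\ra X$ projective, $Y$ smooth over $k$ and $n\in\bbZ$. (See \cite[Proposition~2.2.27]{Ayoub07}.)

\smallskip
For $C\in\sM(k)$ and $M\in\sM(X)$ we abbreviate $a^*C\otimes M$ to $C\otimes M$. This is an object of $\sM(X)$ with realization $C_\bbC\otimes_\bbC M_\bbC$. A morphism $u:C\otimes N\ra M[i]$ in $\Db(\sM(X))$ therefore defines a linear map
\[
C_\bbC\ra\Hom(N_\bbC,M_\bbC[i]),\qquad c\mapsto u_c .
\]

\begin{lemm}\label{lemm:param}
Let $M,N\in\sM(X)$ and $i\in\bbZ$. There exist $C\in\sM(k)$ and $u:C\otimes N\ra M[i]$ such that $c\mapsto u_c$ is surjective.
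\end{lemm}

\begin{proof}
Represent $a_*\underline{\Hom}(N,M)$ by a bounded complex $R^\bullet$ of objects of $\sM(k)$. By \textbf{(M2)}, the complexified realization of $H^i(R^\bullet)$ is $\Hom(N_\bbC,M_\bbC[i])$. Let $C$ be the kernel of $R^i\ra R^{i+1}$. The morphism $C\ra R^\bullet[i]$ is surjective on $H^0$, and we take for $u$ the morphism obtained from it by adjunction.
\end{proof}

\subsection{Perverse sheaves of geometric origin}

\begin{defi}
We denote by $\sG(X)$ the smallest full subcategory of $\sP(X)$ which contains the $M_\bbC$, for $M\in\sM(X)$, and is stable under subquotients and extensions.
\end{defi}

\begin{lemm}\label{lemm:simple}
Every simple object of $\sG(X)$ is a direct summand of $P_\bbC$ for some $P\in\sM(X)$.
\end{lemm}

\begin{proof}
The objects of $\sM(X)$ have finite length by \textbf{(M1)}. So it is enough to prove that $P_\bbC$ is semisimple when $P$ is simple. Consider the objects $A\in\DA(X)$ such that every simple subquotient of every $H^0_\sM(A[i])$ has a semisimple realization. They form a thick subcategory. It contains the generators in \textbf{(M3)} by the decomposition theorem \cite[Th\'eor\`eme~6.2.5]{BBD}, so it is the whole of $\DA(X)$. We conclude because $P$ is a quotient of some $H^0_\sM(A)$.
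\end{proof}

\begin{prop}\label{prop:quotient}
Every object of $\sG(X)$ is a quotient of $N_\bbC$ for some $N\in\sM(X)$.
\end{prop}

\begin{proof}
We argue by induction on the length of $K\in\sG(X)$. Suppose that $K\neq0$ and let $A\subseteq K$ be a simple subobject. Choose an epimorphism $N_\bbC\ra K/A$ and put $K_1=K\times_{K/A}N_\bbC$. Then $K_1$ surjects onto $K$, and it is an extension of $N_\bbC$ by $A$. Let $e:N_\bbC\ra A[1]$ be its class.

By Lemma~\ref{lemm:simple} there are a motive $P$ and morphisms $\iota:A\ra P_\bbC$, $\pi:P_\bbC\ra A$ with $\pi\iota=\mathrm{id}$. By Lemma~\ref{lemm:param} there are $u:C\otimes N\ra P[1]$ and $c\in C_\bbC$ with $u_c=\iota[1]\circ e$. As $C$ is dualizable, $u$ corresponds to a morphism $N\ra C^\vee\otimes P[1]$, that is, to an exact sequence
\[
0\ra C^\vee\otimes P\ra U\ra N\ra0
\]
in $\sM(X)$. The push-out of its realization along $c\otimes\pi:C_\bbC^\vee\otimes P_\bbC\ra A$ has class $\pi[1]\circ u_c=e$. Hence there is a morphism $U_\bbC\ra K_1$ compatible with the projections to $N_\bbC$. Together with $\pi$, it gives an epimorphism $(U\oplus P)_\bbC\ra K_1$.
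\end{proof}

\subsection{Matrix coefficients}\label{subsec:coeff}

Let $F$ be a covariant and $F'$ a contravariant $\bbC$-linear functor from $\sG(X)$ to complex vector spaces. We write $\varphi_*=F(\varphi)$ and $\varphi^*=F'(\varphi)$. Let $\fP(F,F')$ be the vector space spanned by symbols
\[
[M,\alpha,\beta],\qquad M\in\sM(X),\ \alpha\in F(M_\bbC),\ \beta\in F'(M_\bbC),
\]
subject to the following rules.

\smallskip
\textbf{(R1)} The symbol $[M,\alpha,\beta]$ is bilinear in $(\alpha,\beta)$.

\smallskip
\textbf{(R2)} For every morphism $\varphi:N\ra M$ in $\sM(X)$, we have $[M,\varphi_*\alpha,\beta]=[N,\alpha,\varphi^*\beta]$.

\smallskip
We define $\fP_\sG(F,F')$ in the same way, using all objects and morphisms of $\sG(X)$. In both spaces a sum of symbols is again a symbol, attached to the direct sum of the objects.

For $X=\Spec k$, $F(V)=V$ and $F'(V)=V^\vee$, we obtain a ring $\fP(k)$. It is the ring of functions on the motivic Galois group $G_\mot(k)_\bbC$. Through the comparison between de Rham and Betti cohomology, it is also the complexification of the ring of formal periods over $k$, with $2\pi i$ inverted (see \cite[Chapter~13]{HMS}). The period map becomes the homomorphism
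\[
\ev:\fP(k)\ra\bbC,\qquad[C,c,\lambda]\mapsto\lambda(c).
\]
We denote its kernel by $J$.

For a finite-dimensional vector space $V$ we have $F(V\otimes K)=V\otimes F(K)$ and $F'(V\otimes K)=V^\vee\otimes F'(K)$. The formula
\[
[C,c,\lambda]\cdot[M,\alpha,\beta]=[C\otimes M,c\otimes\alpha,\lambda\otimes\beta]
\]
thus makes $\fP(F,F')$ a $\fP(k)$-module. Dividing it by $J\cdot\fP(F,F')$ amounts to imposing a third rule, which replaces a constant period by its value.

\smallskip
\textbf{(R3)} We have $[C\otimes M,c\otimes\alpha,\lambda\otimes\beta]=\lambda(c)\,[M,\alpha,\beta]$.

\begin{prop}\label{prop:coend}
If $F$ is right exact, then $[M,\alpha,\beta]\mapsto[M_\bbC,\alpha,\beta]$ defines an isomorphism
\[
\fP(F,F')\otimes_{\fP(k)}\bbC\xrightarrow{\ \sim\ }\fP_\sG(F,F').
\]
\end{prop}

\begin{proof}
Rule \textbf{(R3)} holds in the target, by functoriality for $c\otimes\mathrm{id}:M_\bbC\ra C_\bbC\otimes M_\bbC$. So the map is well defined. All the computations below take place in its source.

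\medskip
\underline{Step 1}: We prove that the identity in \textbf{(R2)} holds for every morphism of perverse sheaves $\varphi:N_\bbC\ra M_\bbC$. By Lemma~\ref{lemm:param} we have $\varphi=u_c$ for some $u:C\otimes N\ra M$ and $c\in C_\bbC$. Let $(c_j)$ be a basis of $C_\bbC$ and $(\lambda_j)$ the dual basis. Then $u_*(c\otimes\alpha)=\varphi_*\alpha$ and $u^*\beta=\sum_j\lambda_j\otimes u_{c_j}^*\beta$. Therefore
\[
[M,\varphi_*\alpha,\beta]=\sum_j[C\otimes N,c\otimes\alpha,\lambda_j\otimes u_{c_j}^*\beta]=\sum_j\lambda_j(c)\,[N,\alpha,u_{c_j}^*\beta]=[N,\alpha,\varphi^*\beta].
\]

\medskip
\underline{Step 2}: Let $K\in\sG(X)$, $\alpha\in F(K)$ and $\beta\in F'(K)$. Using Proposition~\ref{prop:quotient}, choose an epimorphism $\pi:N_\bbC\ra K$ and a lift $\tilde\alpha\in F(N_\bbC)$ of $\alpha$. Put
\[
\langle K,\alpha,\beta\rangle=[N,\tilde\alpha,\pi^*\beta].
\]
The same proposition gives an exact sequence $N'_\bbC\xrightarrow{\varphi}N_\bbC\ra K\ra0$. Two lifts of $\alpha$ differ by some $\varphi_*\alpha'$, and $[N,\varphi_*\alpha',\pi^*\beta]=[N',\alpha',0]=0$ by Step~1. So the lift does not matter. If $\pi_1$ and $\pi_2$ are two epimorphisms, with lifts $\tilde\alpha_1$ and $\tilde\alpha_2$, then $(\tilde\alpha_1,0)$ and $(0,\tilde\alpha_2)$ are two lifts for the epimorphism $(\pi_1,\pi_2)$. So the epimorphism does not matter either.

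\medskip
\underline{Step 3}: The element $\langle K,\alpha,\beta\rangle$ is bilinear in $(\alpha,\beta)$. Let $\psi:K\ra K'$ be a morphism and $\beta'\in F'(K')$. Choose an epimorphism $\pi':N'_\bbC\ra K'$. Computing with the epimorphism $(\psi\pi,\pi')$ and the lift $(\tilde\alpha,0)$ of $\psi_*\alpha$, we find
\[
\langle K',\psi_*\alpha,\beta'\rangle=[N,\tilde\alpha,\pi^*\psi^*\beta']=\langle K,\alpha,\psi^*\beta'\rangle .
\]
Hence $[K,\alpha,\beta]\mapsto\langle K,\alpha,\beta\rangle$ is well defined on $\fP_\sG(F,F')$. It is inverse to the map of the statement.
\end{proof}

\section{Euler--Mellin periods}\label{sec:periods}

From now on $S$ is a smooth affine $k$-variety of pure dimension $d$, the point $x\in S(\bbC)$ is fixed, and $X=S\times T$. The coordinates on $T$ are $t_1,\dots,t_r$.

\subsection{De Rham classes}

Let $D$ be the ring of global algebraic differential operators on $X_\bbC$. It is generated by the differential operators on $S_\bbC$, the $t_j^{\pm1}$ and the operators $s_j=-t_j\partial_{t_j}$. We have $t_js_j=(s_j+1)t_j$.

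For $K\in\sP(X)$, let $\sH(K)$ be the regular holonomic module on $X_\bbC$ whose perverse de Rham complex is $K$, and put
\[
\dR(K)=\Gamma(X_\bbC,\sH(K)).
\]
Since $X$ is affine, the Riemann--Hilbert correspondence \cite[Chapter~7]{HTT} shows that $\dR$ is an exact and fully faithful functor to $D$-modules. Its essential image is stable under submodules, quotients and extensions. Moreover, the complex of holomorphic solutions of $\sH(K)$ is
\begin{equation}\label{eq:sol}
\R\underline{\Hom}_D(\dR(K),\sO_{X^\an})\simeq\bbD K[-d-r],
\end{equation}
where $\bbD$ is Verdier duality.

\begin{defi}
We denote by $\sE$ the colimit, over the open neighbourhoods $U$ of $x$ in $S^\an$, of the rings of holomorphic functions $h$ on $U\times\bbC^r$ which satisfy
\[
|h(y,s)|\leqslant A\,e^{R(|s_1|+\dots+|s_r|)}
\]
for some constants $A$ and $R$.
\end{defi}

The ring $\sE$ is an integral domain and a $D$-module. The differential operators on $S$ act on the variable $y$, the element $s_j$ acts by multiplication, and $t_j$ acts by the shift $s_j\mapsto s_j+1$.

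\subsection{Twisted cycles}

Let $\varepsilon:\bbC^r\ra X^\an$ be the map $u\mapsto(x,e^{u_1},\dots,e^{u_r})$. The space of twisted cycles of $K\in\sP(X)$ is
\[
\B(K)=H^{-d}_c(\bbC^r,\varepsilon^*\bbD K).
\]
It is a topological invariant of $K$, and it is contravariant in $K$. When $d=0$, it is the homology of the universal cover of $T^\an$ with coefficients dual to $K$.

\begin{lemm}\label{lemm:Borel}
The complex $\R\Gamma_c(\bbC^r,\varepsilon^{-1}\sO_{X^\an})$ is concentrated in degree $r$, and its cohomology in that degree is isomorphic to $\sE$ as a $D$-module.
\end{lemm}

\begin{proof}
This is the Fourier--Borel transform with parameters (compare \cite[\S4.5]{Hormander}). The sheaf $\varepsilon^{-1}\sO_{X^\an}$ is the restriction of $\sO_{S^\an\times\bbC^r}$ to $\{x\}\times\bbC^r$. By base change for direct images with proper supports, the groups to be computed are the colimits of the groups
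\[
H^i_{U\times\Delta_R}(U\times\bbC^r,\sO).
\]
Here $U$ runs through the Stein neighbourhoods of $x$, and $\Delta_R$ is the closed polydisc of radius $R$.

For $L\subseteq\{1,\dots,r\}$, let $V_L\subseteq U\times\bbC^r$ be the Stein open subset on which $|u_j|>R$ for all $j\in L$. The groups above are the cohomology of the augmented \v{C}ech complex whose term of degree $i$ is $\bigoplus_{|L|=i}\sO(V_L)$. Laurent expansion gives $\sO(V_L)=\bigoplus_{I\subseteq L}O_I$, where $O_I\subseteq\sO(V_I)$ consists of the series in which the exponent of $u_j$ is negative exactly when $j\in I$. The complex splits accordingly. The summand indexed by $I$ is the tensor product of $O_I$ with the augmented cochain complex of the simplex on the complement of $I$, up to a shift. It is acyclic unless $I=\{1,\dots,r\}$. Only degree $r$ remains, where we find the series
\[
g=\sum_{n\in\bbN^r}a_n(y)\,u_1^{-n_1-1}\cdots u_r^{-n_r-1}
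\]
which converge on $V_{\{1,\dots,r\}}$.

Integrating over a torus of large radius, put
\[
\widehat g(y,s)=\frac1{(2\pi i)^r}\oint g(y,u)\,e^{s_1u_1+\dots+s_ru_r}\,du_1\cdots du_r=\sum_na_n(y)\frac{s^n}{n!}.
\]
After shrinking $U$, the integral shows that $\widehat g\in\sE$, and the series shows that $g\mapsto\widehat g$ is injective. Conversely, if $\sum_na_n(y)s^n/n!$ is bounded by $Ae^{R(|s_1|+\dots+|s_r|)}$, then Cauchy's inequalities give $|a_n(y)|\leqslant A(eR)^{n_1+\dots+n_r}$. So the map is bijective in the colimit.

The integral makes sense for every $g\in\sO(V_{\{1,\dots,r\}})$ and vanishes on coboundaries. It commutes with differential operators in $y$. It takes multiplication by $t_j=e^{u_j}$ to the shift of $s_j$, and $-t_j\partial_{t_j}=-\partial_{u_j}$ to multiplication by $s_j$. Hence it is $D$-linear.
\end{proof}

\begin{prop}\label{prop:cycles}
There is an isomorphism $\B(K)\simeq\Hom_D(\dR(K),\sE)$, functorial in $K\in\sP(X)$.
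\end{prop}

\begin{proof}
The ring $D$ is Noetherian and of finite global dimension. So $\dR(K)$ has a finite resolution by finitely generated projective modules, and $\R\Hom_D(\dR(K),-)$ commutes with $\varepsilon^{-1}$ and with $\R\Gamma_c$. By \eqref{eq:sol} and Lemma~\ref{lemm:Borel} we get
\[
\R\Gamma_c(\bbC^r,\varepsilon^*\bbD K)[-d-r]\simeq\R\Hom_D(\dR(K),\sE)[-r].
\]
It remains to take cohomology in degree $r$.
\end{proof}

We use this isomorphism as an identification. For $\omega\in\dR(K)$ and $\gamma\in\B(K)$ we put
\[
\int_\gamma\omega=\gamma(\omega)\in\sE .
\]
When $K=M_\bbC$, these functions are called the \emph{periods} of $M$. The formula for $\widehat g$ shows that the deck transformations of $\bbC^r$ over $T^\an$ act on $\B(K)$ through multiplication by the monomials in the functions $q_j^{\pm1}$, where $q_j=e^{2\pi is_j}$.

\subsection{Integrals}\label{subsec:integrals}

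Let us check that the integrals \eqref{eq:EM} are periods in this sense. Let $p:Y\ra S$ be a smooth affine morphism of relative dimension $n$. Let $Z\subseteq Y$ be a relative divisor with simple normal crossings, possibly empty, and let $v$ be the inclusion of its complement. Let $f_1,\dots,f_r$ be invertible functions on $Y$, so that $(p,f)$ is a morphism from $Y$ to $X$. Put
\[
M=H^0\bigl((p,f)_*v_!\bbQ[n+d]\bigr)\in\sM(X).
\]
The usual computation of the direct image through the graph of $f$ (compare \cite[\S1]{LS1}) identifies $\dR(M_\bbC)$ with the cohomology in degree $n$ of the twisted de Rham complex
\[
\Bigl(\Gamma\bigl(Y_\bbC,\Omega^\bullet_{Y/S}(\log Z)(-Z)\bigr)[s_1,\dots,s_r],\ d+\sum_js_j\frac{df_j}{f_j}\wedge\Bigr).
\]
Vector fields on $S$ act by the Gauss--Manin connection, and $t_j$ acts by shifting $s_j$ and multiplying by $f_j$.

Consider the covering of $Y^\an$ on which the $\log f_j$ are defined. Let $\gamma_x$ be an $n$-chain in the fibre of this covering over $x$, with boundary above $Z$. As $\gamma_x$ is compact, it can be transported to chains $\gamma_y$ in the nearby fibres, and the functions $\int_{\gamma_y}f_1^{s_1}\cdots f_r^{s_r}\omega$ belong to $\sE$. By Stokes' formula and differentiation under the integral sign, they define a $D$-linear map $\dR(M_\bbC)\ra\sE$. This is an element of $\B(M_\bbC)$, whose periods are the integrals \eqref{eq:EM}.

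\subsection{Formal periods}\label{subsec:formal}

\begin{defi}
The space of formal Euler--Mellin periods is $\fP(X)=\fP(\dR,\B)$. The period map is
\[
\per:\fP(X)\ra\sE,\qquad[M,\omega,\gamma]\mapsto\int_\gamma\omega .
\]
\end{defi}

Pull-backs along morphisms of pairs over $X$ and boundary maps in relative cohomology come from morphisms in $\sM(X)$. Change of variables and Stokes' formula are thus instances of \textbf{(R2)}, as they are for numerical periods. Integration by parts and the contiguity relations are contained in the definition of $\dR$.

Fubini's formula takes the following form. Let $\delta:S\times T\times T\ra X\times X$ be induced by the diagonal of $S$, and let $m:S\times T\times T\ra X$ be induced by the multiplication of $T$. Put
\[
M\star N=H^0\bigl(m_*\delta^!(M\boxtimes N)[d]\bigr).
\]
On $D$-modules, $\delta^![d]$ and $m_*$ are right exact. In degree zero, the first is the tensor product over $\sO(S_\bbC)$, and the second identifies the two actions of each $s_j$. Hence
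\begin{equation}\label{eq:conv}
\dR((M\star N)_\bbC)=\dR(M_\bbC)\otimes_{\sO(S_\bbC)[s]}\dR(N_\bbC),
\end{equation}
where the $t_j$ act diagonally and vector fields on $S$ act by the Leibniz rule. For $\gamma\in\B(M_\bbC)$ and $\gamma'\in\B(N_\bbC)$, the map $\gamma\gamma':\omega\otimes\omega'\mapsto\gamma(\omega)\gamma'(\omega')$ is $D$-linear. The formula
\[
[M,\omega,\gamma]\cdot[N,\omega',\gamma']=[M\star N,\omega\otimes\omega',\gamma\gamma']
\]
defines a multiplication on $\fP(X)$, and $\per$ is multiplicative.

\section{Main theorem}\label{sec:main}

\subsection{Statement}

Let $\sE^\geo$ be the set of functions $h\in\sE$ such that the module $Dh$ is isomorphic to $\dR(K)$ for some $K\in\sG(X)$. These are the functions of exponential type whose system of differential-difference equations is of geometric origin over $k$.

\begin{theo}\label{theo:main}
The period map induces an isomorphism
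\[
\fP(X)\otimes_{\fP(k)}\bbC\xrightarrow{\ \sim\ }\sE^\geo .
\]
In other words, every linear relation among Euler--Mellin periods is a consequence of the rules \textbf{\textup{(R1)}}, \textbf{\textup{(R2)}} and \textbf{\textup{(R3)}}, and the Euler--Mellin periods are exactly the elements of $\sE^\geo$.
\end{theo}

\subsection{Proof of the theorem}

The functor $\dR$ is exact. By Proposition~\ref{prop:coend}, it suffices to show that the map
\[
\fP_\sG(\dR,\B)\ra\sE,\qquad[K,\omega,\gamma]\mapsto\gamma(\omega),
\]
is injective with image $\sE^\geo$.

\medskip
\underline{Step 1}: Every element of the source is a symbol $[K,\omega,\gamma]$. Suppose that $\gamma(\omega)=0$. The submodule $D\omega$ of $\dR(K)$ is equal to $\dR(K')$ for a subobject $\iota:K'\ra K$, and $K'$ belongs to $\sG(X)$. As $\gamma$ is $D$-linear, it vanishes on $D\omega$. By Proposition~\ref{prop:cycles}, the twisted cycle $\iota^*\gamma\in\B(K')$ is zero. Therefore
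\[
[K,\omega,\gamma]=[K',\omega,\iota^*\gamma]=0 .
\]

\medskip
\underline{Step 2}: If $h=\gamma(\omega)$, then $Dh$ is a quotient of $D\omega$, so that $h\in\sE^\geo$. Conversely, let $h\in\sE^\geo$ and write $Dh=\dR(K)$. By Proposition~\ref{prop:cycles}, the inclusion of $Dh$ in $\sE$ is a twisted cycle $\gamma\in\B(K)$. The function $h$ is the image of $[K,h,\gamma]$. This proves Theorem~\ref{theo:main}. \qed

\subsection{First consequences}

\subsubsection*{Algebraic and differential relations}

Although Theorem~\ref{theo:main} is a linear statement, it accounts for polynomial relations as well.

\begin{coro}
Let $z_1,\dots,z_n\in\fP(X)$, and let $Q$ be a polynomial with complex coefficients such that $Q(\per z_1,\dots,\per z_n)=0$. Then $Q(z_1,\dots,z_n)$ belongs to $J\cdot\fP(X)$.
\end{coro}

\begin{proof}
The period map is multiplicative by \S\ref{subsec:formal}, and its kernel is $J\cdot\fP(X)$.
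\end{proof}

The regular functions on $S$, the $s_j$ and the $q_j^{\pm1}$ are periods, obtained by taking $Y=S$ and $f_j=1$ in \S\ref{subsec:integrals}. So they may be used as coefficients of $Q$. The next corollary shows that relations involving derivatives are covered too.

\begin{coro}
The Euler--Mellin periods form a subring of $\sE$ which is stable under $D$ and under the derivations $\partial/\partial s_j$.
\end{coro}

\begin{proof}
Only the last assertion needs a proof. Let $h\in\sE^\geo$ and $\partial=\partial/\partial s_j$. The derivation $\partial$ preserves $\sE$, and its commutator with an element of $D$ belongs to $D$. Hence $E=Dh+\partial(Dh)$ is a $D$-submodule of $\sE$, and $\partial$ induces a $D$-linear surjection $Dh\ra E/Dh$. Since $\sG(X)$ is stable under subquotients and extensions, $\partial h$ belongs to $\sE^\geo$.
\end{proof}

\subsubsection*{From identities to isomorphisms of motives}

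In the irreducible case, a single identity between functions determines the motive up to a constant twist.

\begin{coro}
Let $M,N\in\sM(X)$ be such that $M_\bbC$ and $N_\bbC$ are simple. If $M$ and $N$ have a non-zero period in common, then $N\simeq C\otimes M$ for a Nori motive $C\in\sM(k)$ of rank one.
\end{coro}

\begin{proof}
If $h$ is the common period, then $Dh$ is a non-zero subquotient of both $\dR(M_\bbC)$ and $\dR(N_\bbC)$. Thus $M_\bbC\simeq N_\bbC$. The complex $a_*\underline{\Hom}(M,N)$ has no cohomology in negative degrees, and its cohomology $C$ in degree zero has rank one. The evaluation morphism $C\otimes M\ra N$ becomes an isomorphism after realization, so it is an isomorphism.
\end{proof}

In particular, the $\ell$-adic realizations of $M$ and $N$ differ by a character of the Galois group of $k$.

\section{Galois groups}\label{sec:Galois}

In this section $S=\Spec k$, so that $X=T$. We write $\bbC(s)$ and $\bbC(q)$ for the fields of rational functions in the $s_j$ and in the $q_j$. These $2r$ functions are algebraically independent, and we put $\Omega=\bbC(s,q)$.

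\subsection{Reminder on the Mellin transform}

Let $\Diff$ be the category of finite-dimensional $\bbC(s)$-vector spaces with commuting bijective operators $t_1,\dots,t_r$, where $t_j$ is semilinear for the shift of $s_j$. It is a Tannakian category over $\bbC$, and the forgetful functor is a fibre functor over $\bbC(s)$. For $K\in\sP(T)$, put
\[
w(K)=\bbC(s)\otimes_{\bbC[s]}\dR(K).
\]
This functor is exact. We use the following results.

\smallskip
\textbf{(T1)} The dimension of $w(K)$ is finite and equal to the Euler characteristic $\chi(T,K)$. (See \cite{LS1,LS2}.)

\smallskip
\textbf{(T2)} The space $\B(K)\otimes_{\bbC[q^{\pm1}]}\bbC(q)$ has dimension $\chi(T,K)$. This is generic vanishing on the torus. (See \cite[\S3.4]{GL}, and \cite{LMW} for the complex analytic setting.)

\smallskip
\textbf{(T3)} In the Serre quotient $\sP(T)/\Ker w$, the convolutions defined by $m_!$ and $m_*$ agree and make this quotient a rigid tensor category. The dual of $K$ is the pull-back of $\bbD K$ by the inversion of $T$, with the evaluation and coevaluation morphisms given by adjunction. (See \cite[\S3.7]{GL}, and \cite{Kramer} for the complex analytic setting.)

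\begin{lemm}\label{lemm:full}
The functor $w$ identifies $\sP(T)/\Ker w$ with a full subcategory of $\Diff$ stable under subquotients.
\end{lemm}

\begin{proof}
The induced functor is faithful and exact. Let $W$ be a subobject of $w(K)$. Its inverse image in $\dR(K)$ is a $D$-submodule, hence equal to $\dR(K')$ for some $K'\subseteq K$, and $w(K')=W$. Fullness follows by applying this to the graph of a morphism.
\end{proof}

\subsection{The fundamental exact sequence}

Let $\sM^\star$ be the quotient of $\sM(T)$ by the kernel of the exact functor $M\mapsto w(M_\bbC)$. Since $m$ is affine, $m_*$ is right exact, and $\star$ is a symmetric monoidal structure on $\sM(T)$. Its unit is $e_*\bbQ$, where $e$ is the unit section of $T$. By \eqref{eq:conv}, the functor $M\mapsto w(M_\bbC)$ takes $\star$ to the tensor product of $\Diff$. So $\star$ descends to $\sM^\star$, and we obtain a faithful exact tensor functor $w:\sM^\star\ra\Diff$.

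The morphisms in \textbf{(T3)} are built from the six operations, so they exist in $\sM^\star$ by \textbf{(M2)}. They satisfy the duality identities because $w$ is faithful. Thus $\sM^\star$ is rigid.

For $C\in\sM(k)$ we have $e_*C\star M=C\otimes M$. The subquotients of $e_*C$ in $\sM(T)$ are the $e_*C'$ with $C'$ a subquotient of $C$, and $w$ kills none of them except zero. Hence $e_*:\sM(k)\ra\sM^\star$ is a fully faithful tensor functor whose image is stable under subobjects. In particular the unit of $\sM^\star$ has endomorphism ring $\bbQ$, and $\sM^\star$ is a Tannakian category over $\bbQ$.

Let $\Diff^\geo$ be the essential image of $\sG(T)$ in $\Diff$. By Lemma~\ref{lemm:full} and Proposition~\ref{prop:quotient}, it consists of the subquotients of the objects $w(M_\bbC)$. It is therefore a Tannakian subcategory. We denote by $G_\mot^\star$ and $G_\dif$ the groups of tensor automorphisms of the fibre functors of $\sM^\star$ and of $\Diff^\geo$. They are affine group schemes over $\bbC(s)$.

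\begin{theo}\label{theo:exact}
There is an exact sequence
\[
1\ra G_\dif\ra G^\star_\mot\ra G_\mot(k)_{\bbC(s)}\ra1 .
\]
\end{theo}

\begin{proof}
The last morphism is faithfully flat, because $e_*$ is fully faithful with image stable under subobjects (see \cite[III.3.3]{Saavedra}).

Apply \S\ref{subsec:coeff} to $F=w$ and to its $\bbC(s)$-linear dual $F'=w^\vee$. The ring of functions on a Tannakian group is the space of matrix coefficients of the fibre functor (see \cite[\S6]{Deligne}). Every morphism of $\sM^\star$ is a composition of morphisms of $\sM(T)$ and of inverses of morphisms that $w$ makes invertible. So it makes no difference whether functoriality is imposed over $\sM(T)$ or over $\sM^\star$. Hence $\sO(G^\star_\mot)$ is the quotient of $\fP(w,w^\vee)$ by the relations
\[
[M,h\alpha,\beta]=[M,\alpha,h\beta],\qquad h\in\bbC(s).
\]
By Lemma~\ref{lemm:full}, the ring $\sO(G_\dif)$ is the analogous quotient of $\fP_\sG(w,w^\vee)$. Proposition~\ref{prop:coend} now gives
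\[
\sO(G_\dif)=\sO(G^\star_\mot)/J\cdot\sO(G^\star_\mot).
\]
Since $J$ generates the augmentation ideal of $G_\mot(k)_{\bbC(s)}$, the right-hand side is the ring of functions on the kernel of $G^\star_\mot\ra G_\mot(k)_{\bbC(s)}$.
\end{proof}

For $M\in\sM(T)$, let $G_\mot(M)$ and $G_\dif(M)$ be the images of $G^\star_\mot$ and $G_\dif$ in $\mathrm{GL}(w(M_\bbC))$. The second one is the Galois group of the difference module $w(M_\bbC)$. Let $G_0(M)$ be the constant part of $G_\mot(M)$, that is, the largest quotient of $G^\star_\mot$ which factors through both $G_\mot(M)$ and $G_\mot(k)_{\bbC(s)}$. Theorem~\ref{theo:exact} gives an exact sequence
\begin{equation}\label{eq:finite}
1\ra G_\dif(M)\ra G_\mot(M)\ra G_0(M)\ra1 .
\end{equation}

\subsection{Transcendence degree}

Let $\sF$ be the field of fractions of $\sE$. It contains $\Omega$.

\begin{lemm}\label{lemm:constants}
The subfield of $\sF$ fixed by $t_1,\dots,t_r$ is $\bbC(q)$.
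\end{lemm}

\begin{proof}
A fixed element $h_1/h_2$, with $h_1,h_2\in\sE$, is of the form $H(q)$ for a meromorphic function $H$ on $(\bbC^\times)^r$. Suppose first that $r=1$ and that $H$ is not constant. For $c\in\bbC$, the function $h_1-ch_2$ is non-zero and of exponential type. By Jensen's formula it has $O(\rho)$ zeros in the disc of radius $\rho$. Each zero of $H-c$ yields a full coset of $\bbZ$ of zeros of $h_1-ch_2$. So $H$ takes every value only finitely often, and it is rational by Picard's theorem.

For general $r$, this shows that $H$ is rational in each variable when the other variables are general. Hence $H$ is rational by Hurwitz's theorem \cite[Chapter~IX, \S5]{BM}.
\end{proof}

\begin{theo}\label{theo:trdeg}
Let $M\in\sM(T)$, and let $\Omega(M)\subseteq\sF$ be the field generated over $\Omega$ by the periods of $M$. Then
\[
\trdeg_\Omega\Omega(M)=\dim G_\mot(M)-\dim G_0(M).
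\]
\end{theo}

\begin{proof}
By \eqref{eq:finite}, we have to show that the transcendence degree is $\dim G_\dif(M)$. The argument is the standard one from Picard--Vessiot theory (compare \cite{vdPS}).

\medskip
\underline{Step 1}: For $W\in\Diff^\geo$, let $\Sol(W)$ be the $\bbC(q)$-vector space of $\bbC(s)$-linear maps $W\ra\sF$ which commute with the $t_j$. Consider the map
\begin{equation}\label{eq:comp}
\Sol(W)\otimes_{\bbC(q)}\sF\ra\Hom_{\bbC(s)}(W,\sF).
\end{equation}
It is injective. Indeed, take a shortest $\sF$-linear relation among $\bbC(q)$-independent solutions, normalized so that one coefficient is $1$. It is fixed by the $t_j$, so its coefficients lie in $\bbC(q)$ by Lemma~\ref{lemm:constants}, which is absurd.

Write $W=w(K)$. By Proposition~\ref{prop:cycles}, the space $\Sol(W)$ contains $\B(K)\otimes_{\bbC[q^{\pm1}]}\bbC(q)$, whose dimension is that of $W$ by \textbf{(T1)} and \textbf{(T2)}. So this inclusion is an equality and \eqref{eq:comp} is bijective. It follows that $W\mapsto\Sol(W)^\vee$ is a fibre functor over $\bbC(q)$.

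\medskip
\underline{Step 2}: Restrict the two fibre functors to the Tannakian subcategory generated by $w(M_\bbC)$. Let $P$ be the $\Omega$-scheme of tensor isomorphisms between them. It is a torsor under $G_\dif(M)_\Omega$. The isomorphisms \eqref{eq:comp} define a homomorphism $\sO(P)\ra\sF$. The ring $\sO(P)$ is generated by the matrix coefficients of $w(M_\bbC)$ and the inverse of their determinant, so the image generates the field $\Omega(M)$. It remains to prove that this homomorphism is injective.

The field $\Omega$ is the field of fractions of $\bbC(s)\otimes_\bbC\bbC(q)$. Hence, up to a factor in $\Omega^\times$, every element of $\sO(P)$ is a single matrix coefficient $[W,\alpha,\lambda]$ with $\alpha\in W$ and $\lambda\in\Sol(W)$. Its image is $\lambda(\alpha)$. If $\lambda(\alpha)=0$, then $\lambda$ vanishes on the subobject of $W$ generated by $\alpha$, and $[W,\alpha,\lambda]=0$ by functoriality.
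\end{proof}

\end{document}
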